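\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title[A selection principle and applications]{A selection principle and
applications to subspaces of $L_p$, summing norms and cotype}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use the minimax argument behind the Pietsch Domination Theorem to remove
the logarithmic factors from two problems in the local theory of Banach
spaces. The first result is that, for $0<p\le2$, the $p$-th power of the norm
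of an $n$-dimensional subspace of $L_p$ is reproduced within $1\pm\eta$ by
$Cn/\eta^2$ coordinates, with $C$ absolute. Thus the subspace embeds almost
isometrically in $\ell_p^N$ with $N$ linear in $n$, and $p$-summing norms on
$n$-dimensional spaces can be computed with $n$ vectors, up to a constant
factor. The second result is that the same number of vectors suffices for the
Rademacher cotype $q$ constants, $2\le q<\infty$. It rests on a comparison
between weak and strong moments for Rademacher sums.
\end{abstract}
\maketitle

\section{Introduction and motivation}

Many invariants of an $n$-dimensional space are defined by sums of
unrestricted length, and one would like to know how many terms are really
needed. For quadratic sums, linear algebra gives sharp answers. For other sums
the usual substitute is random sampling, which costs logarithmic factors. Two
quadratic facts show what one may hope for.

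\begin{enumerate}
\item[\textbf{1.-)}] If $V\subset\R^N$ has dimension $n$ and $0<\eta<1$, there
are weights $\lambda_i\ge0$, at most $Cn/\eta^2$ of them non-zero, such that
\[
(1-\eta)\sum_i f_i^2\le\sum_i\lambda_if_i^2\le(1+\eta)\sum_if_i^2
\quad\text{for all }f\in V
\]
(Batson, Spielman and Srivastava \cite{BSS}).

\item[\textbf{2.-)}] The $2$-summing norm of an operator on an $n$-dimensional
space, and the Gaussian cotype $2$ constant of such a space, are attained on
$n$ vectors up to an absolute factor (Tomczak-Jaegermann \cite{TJ79}).
\end{enumerate}

The following questions go back to \cite{BLM,Tal90,Tal95} and to
\cite{TJ89,Sza,JS94,Junge}, respectively.

\begin{problem}\label{P1}
Let $0<p<2$. Does every $n$-dimensional subspace of $L_p$ embed
$(1+\eta)$-isomorphically in $\ell_p^N$ with $N\le C(p,\eta)\,n$?
\end{problem}

\begin{problem}\label{P2}
On an $n$-dimensional space, can the $p$-summing norms, $1\le p<2$, and the
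Rademacher cotype constants be computed with $n$ vectors, up to a constant
factor?
\end{problem}

We answer both in the affirmative. Throughout, scalars are real,
$[N]=\{1,\dots,N\}$, the $\e_i$ are independent random signs, and $C,C_0,C_1$
denote absolute constants. The value of $C$ may change from line to line.

\begin{theorem}\label{A}
Let $0<p\le2$ and $0<\eta<1$, and let $V\subset\R^N$ be a subspace of dimension
at most $n$. There are weights $\lambda_i\ge0$, at most $Cn/\eta^2$ of them
non-zero, such that
\begin{equation}\label{sparse}
(1-\eta)\sum_{i=1}^N|f_i|^p\le\sum_{i=1}^N\lambda_i|f_i|^p
\le(1+\eta)\sum_{i=1}^N|f_i|^p\quad\text{for all }f\in V.
\end{equation}
\end{theorem}

The best bounds known to us for $0<p<2$, $p\neq1$, are of order
$n\log n(\log\log n)^2$ \cite{Tal95,Zva}. For $p=1$, Reis and Rothvoss
\cite{RR26} recently obtained $Cn\eta^{-2}\log(2/\eta)$, so in that case our
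gain is only in the dependence on $\eta$.

The method comes from the abstract Pietsch Domination Theorem of Pellegrino,
Santos and Seoane-Sep\'ulveda \cite{PSS}. There, an inequality is tested on all
finite families with arbitrary weights. Each family is handled by a measure of
its own, and Ky Fan's Lemma produces one measure that handles them all. We run
this argument with the coordinate weights in the role of the measure.

As an illustration, take $p=1$. Let $g=\sum_j|f^j|$ with $f^j\in V$, and let
$\theta_j$ be independent Cauchy variables. Then $\zeta=\sum_j\theta_jf^j$ is a
single random element of $V$, and
\[
\PP(|\zeta_i|>1)=\tfrac2\pi\arctan g_i .
\]
So a choice of signs that balances the level sets of the elements of $V$ also
balances $\arctan g$, however long the family $(f^j)$ is. The level sets have
small Vapnik--Chervonenkis dimension and can be balanced with no logarithmic
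loss. Difference quotients of $\arctan$ then give weights for each family, and
Ky Fan's Lemma makes the weights independent of the family. The general form of
this argument is what we call the ``Selection Principle''.

Our second contribution concerns cotype. It does not follow from Theorem
\ref{A}, because a Rademacher average is not a sum over coordinates. We use Ky
Fan's Lemma once more to select few vectors whose weak moments are dominated by
those of the original sum. We then prove that domination of weak moments by a
Rademacher sum implies domination of the expected norm.

\section{The Selection Principle}

We need only the following finite-dimensional case of the lemma used in
\cite[Section 4]{PSS}. It is a form of the minimax theorem.

\begin{lemma}[Ky Fan]\label{kf}
Let $\mathcal W\subset\R^N$ be compact and convex, and let $\mathcal F$ be a
convex set of affine functions on $\R^N$. If each $F\in\mathcal F$ is
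non-positive at some point of $\mathcal W$, then there is $w\in\mathcal W$ with
$F(w)\le0$ for all $F\in\mathcal F$.
\end{lemma}

Let $X$ be any non-empty set and $R:X\times[N]\to[0,\infty)$ any mapping. Let
$\mathcal C$ be the convex cone of all vectors $g\in\R^N$ of the form
\[
g_i=\sum_{j=1}^m\alpha_jR(x_j,i),\qquad m\in\mathbb N,\ \alpha_j\ge0,\ x_j\in X.
\]
Note that $\|\cdot\|_1$ is additive on $\mathcal C$.

\begin{definition}
Let $0<\kappa\le1$. A $C^1$ function $\Xi:[0,\infty)\to[0,1]$ is a
$\kappa$-cutoff if $0\le\Xi'\le1$ everywhere and $\Xi'\ge\kappa$ on $[0,1]$.
\end{definition}

\begin{theorem}[Selection Principle]\label{SP}
Let $\Xi$ be a $\kappa$-cutoff and put
\[
D=\E\sup_{g\in\mathcal C}\Big|\sum_{i=1}^N\e_i\,\Xi(g_i)\Big|.
\]
There is $y\in[-1,1]^N$, with at least $cN$ coordinates equal to $-1$, such that
\begin{equation}\label{sp}
\Big|\sum_{i=1}^Ny_iR(x,i)\Big|\le\frac{128\,D}{\kappa N}\sum_{i=1}^NR(x,i)
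\quad\text{for all }x\in X.
\end{equation}
Here $c>0$ depends only on $\kappa$.
\end{theorem}

\begin{proof}
Consider the compact, convex and symmetric set
\[
K=\Big\{y\in[-1,1]^N:\ |\langle y,g\rangle|\le\frac{16D}{N}\|g\|_1
\text{ for all }g\in\mathcal C\Big\}.
\]
For $J\subset[N]$ and $s\in\{-1,1\}^N$ let
\[
M_J(s)=\max\{\langle s,y\rangle:\ y\in K,\ y_i=0\text{ for }i\in J\}\ge0 .
\]

\emph{Step 1. If $|J|\le N/4$, then $\E M_J(\e)\ge\kappa N/4$.}
By Jensen's inequality, omitting the indices in $J$ does not increase $D$.
Hence at least half of the sign vectors $s$ satisfy
\begin{equation}\label{good}
\Big|\sum_{i\notin J}s_i\,\Xi(g_i)\Big|\le2D\quad\text{for all }g\in\mathcal C.
\end{equation}
Fix such an $s$ and put
\[
\mathcal W=\Big\{w\in[0,1]^N:\ w_i=0\text{ for }i\in J,\quad
\sum_iw_i\ge\frac{\kappa N}2\Big\}.
\]
For $g,h\in\mathcal C$ with $\|g\|_1+\|h\|_1\le N/4$, define
\[
F_{g,h}(w)=\sum_is_iw_i(g_i-h_i)-4D .
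\]
These affine functions form a convex set. Given $g$ and $h$, take $w_i=0$ for
$i\in J$ and
\[
w_i=\int_0^1\Xi'\big(tg_i+(1-t)h_i\big)\,dt\quad\text{for }i\notin J.
\]
At most $N/4$ indices have $g_i+h_i>1$. So $w_i\ge\kappa$ for at least $N/2$
indices, and $w\in\mathcal W$. For $i\notin J$ we have
$w_i(g_i-h_i)=\Xi(g_i)-\Xi(h_i)$, so \eqref{good} gives $F_{g,h}(w)\le0$.

By Lemma \ref{kf}, one $w\in\mathcal W$ serves all pairs $(g,h)$. Taking first
$h=0$ and then $g=0$, and rescaling, we see that $y=(s_iw_i)_i$ belongs to $K$.
Thus $M_J(s)\ge\sum_iw_i\ge\kappa N/2$, which proves Step 1.

\emph{Step 2. Reaching the boundary of the cube.}
Changing one sign changes $M_J$ by at most $2$. The bounded differences
inequality \cite{McD} therefore gives
\[
\PP\big(M_J(\e)\le\kappa N/8\big)\le\exp(-\kappa^2N/128)
\quad\text{for }|J|\le N/4 .
\]
Choose $0<c\le1/8$ with $2c\log(e/(2c))<\kappa^2/128$. There are at most
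$(e/(2c))^{2cN}$ sets $J$ with $|J|\le2cN$. So some $s$ satisfies
$M_J(s)>\kappa N/8$ for all of them.

Let $y$ maximize $\langle s,y\rangle$ on $(8/\kappa)K\cap[-1,1]^N$, and let
$J=\{i:|y_i|=1\}$. Suppose that $|J|\le2cN$. Then there is $z\in(8/\kappa)K$
that vanishes on $J$ and has $\langle s,z\rangle>N\ge\langle s,y\rangle$. For
small $t>0$ the point $(1-t)y+tz$ lies in $(8/\kappa)K\cap[-1,1]^N$,
contradicting the choice of $y$. Hence $|J|>2cN$, and one of $y$, $-y$ has the
required properties.
\end{proof}

\begin{remark}
Step 2 is the partial colouring argument of Rothvoss \cite{Roth}, in the linear
programming form of Eldan and Singh \cite{ES}. Step 1 supplies the width
estimate that it needs. The point of Step 1 is that only the bounded functions
$\Xi(g_i)$ have to be balanced. Large values of $g_i$, which cause the
logarithms in random sampling, are absorbed by the weights.
\end{remark}

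\section{Applications to subspaces of $L_p$ and to summing operators}

\subsection{Finite-dimensional subspaces of $L_p$: a brief summary}

Schechtman \cite{Sch87} showed by random sampling that, for $1\le p<2$, about
$n^2$ coordinates suffice in Problem \ref{P1}. Bourgain, Lindenstrauss and
Milman \cite{BLM} lowered this to $n$ times a power of $\log n$. Talagrand
obtained $n\log n$ for $p=1$ \cite{Tal90} and $n\log n(\log\log n)^2$ for
$1<p<2$ \cite{Tal95}. The range $0<p<1$ was treated by Schechtman and Zvavitch
\cite{SZ} and by Zvavitch \cite{Zva}. A survey is \cite{JS01}.

Linear bounds came first for $p=2$ \cite{BSS}. Reis and Rothvoss reproved that
result by iterating partial colourings \cite{RR20}, and later reached $p=1$ by
a volume argument \cite{RR26}. We borrow their iteration. Two older ideas are
also used below. One is the use of stable variables to replace a family of
functions by a single function, as in the factorization theorems of Nikishin
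and Maurey \cite{Mau}. The other is to follow a random selection by a
Grothendieck--Pietsch factorization, as Bourgain and Tzafriri did \cite{BT}.

For summing norms, Szarek \cite{Sza} showed that $n\log n$ vectors suffice when
$p=1$. Johnson and Schechtman \cite{JS94} obtained $n$ times a power of
$\log n$ when $1<p<2$.

\subsection{Applications to subspaces of $L_p$}

We use the following form of the Vapnik--Chervonenkis theorem, due to Dudley
(see \cite[Theorem 8.3.23 and its proof]{Ver}). Let $\mathcal A$ be a class of
subsets of $[N]$ of VC dimension at most $n$. Then
\begin{equation}\label{vc1}
\E\sup_{A\in\mathcal A}\Big|\sum_{i\in A}\e_i\Big|\le C\sqrt{nN}.
\end{equation}
Moreover, if $i_1,\dots,i_m$ are independent with common law $\mu$ on $[N]$,
then
\begin{equation}\label{vc2}
\E\sup_{A\in\mathcal A}\big|\#\{l:i_l\in A\}-m\mu(A)\big|\le C\sqrt{nm}.
\end{equation}

If $\dim V\le n$, the sets $\{i:f_i>1\}$, $f\in V$, have VC dimension at most
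$n$. Indeed, any $n+1$ coordinates satisfy a non-trivial relation
$\sum c_if_i=0$ on $V$, and we may assume $\sum c_i\ge0$. An $f$ with $f_i>1$
exactly where $c_i>0$ would give $\sum c_if_i>\sum c_i\ge0$. The set
$\{i:|f_i|>1\}$ is a disjoint union of two sets of this class. So \eqref{vc1}
and \eqref{vc2} also hold for the sets $\{i:|f_i|>1\}$, $f\in V$.

\begin{lemma}\label{stable}
Let $0<p\le2$ and
\[
\Xi_p(t)=\frac12\int_0^\infty\big(1-e^{-tu^p}\big)e^{-u}\,du .
\]
Then $\Xi_p$ is a $\kappa$-cutoff with $\kappa=e^{-6}/2$. If $V\subset\R^N$ has
dimension at most $n$, $X=V$ and $R(f,i)=|f_i|^p$, then
\[
\E\sup_{g\in\mathcal C}\Big|\sum_i\e_i\,\Xi_p(g_i)\Big|\le C\sqrt{nN}.
\]
\end{lemma}

\begin{proof}
We have $\Xi_p'(t)=\frac12\int_0^\infty u^pe^{-tu^p-u}\,du\le\Gamma(1+p)/2\le1$.
For $t\le1$, the interval $1\le u\le2$ alone contributes at least $e^{-6}/2$.

By homogeneity, each $g\in\mathcal C$ has the form $g_i=\sum_j|f^j_i|^p$ with
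$f^j\in V$. Let $\theta_j$ be independent symmetric $p$-stable variables,
normalized by $\E\cos(u\theta_j)=e^{-|u|^p}$. Put $\zeta=\sum_j\theta_jf^j\in V$.
Then $\E\cos(u\zeta_i)=e^{-|u|^pg_i}$. Since
$\int_0^\infty e^{-u}\cos(ut)\,du=(1+t^2)^{-1}$, we get
\[
2\,\Xi_p(g_i)=\E\,\frac{\zeta_i^2}{1+\zeta_i^2}
=\int_0^\infty\PP\big(|\zeta_i/r|>1\big)\,d\nu(r),
\]
where $\nu$ is the probability measure with distribution function
$r^2/(1+r^2)$. As $\zeta/r\in V$, every sign vector $s$ satisfies
\[
\Big|\sum_is_i\,\Xi_p(g_i)\Big|
\le\frac12\sup_{f\in V}\Big|\sum_{i:\,|f_i|>1}s_i\Big|.
\]
The right-hand side does not depend on $g$, and \eqref{vc1} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Suppose that $\lambda\in[0,\infty)^N$ has $M$ non-zero coordinates. Apply
Theorem \ref{SP} and Lemma \ref{stable} to the space of vectors
$(\lambda_i^{1/p}f_i)_{i:\lambda_i>0}$, $f\in V$. The new weights
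$\lambda_i'=(1+y_i)\lambda_i$ are non-negative, at most $(1-c)M$ of them are
non-zero, and
\[
\Big|\sum_i\lambda_i'|f_i|^p-\sum_i\lambda_i|f_i|^p\Big|
\le C_1\sqrt{\frac nM}\,\sum_i\lambda_i|f_i|^p\quad\text{for all }f\in V.
\]
Both $c$ and $C_1$ are absolute. Start from $\lambda=(1,\dots,1)$ and repeat
this step as long as $M>C_0n/\eta^2$. The successive values of $M$ decrease
geometrically, so the relative errors $\delta_k$ satisfy
\[
\sum_k\delta_k\le\frac{C_1\eta}{\sqrt{C_0}\,(1-\sqrt{1-c})}\le\frac\eta2
\]
if $C_0$ is large enough. Then $\prod_k(1-\delta_k)\ge1-\eta$ and
$\prod_k(1+\delta_k)\le1+\eta$, which gives \eqref{sparse}.
\end{proof}

We can now answer Problem \ref{P1}.

\begin{theorem}\label{emb}
Let $0<p\le2$ and $0<\eta<1$. For every $n$-dimensional subspace $E$ of
$L_p(\mu)$ there are $N\le Cn/\eta^2$ and a linear map $U:E\to\ell_p^N$ with
\[
(1-\eta)\|f\|_p^p\le\|Uf\|_p^p\le(1+\eta)\|f\|_p^p\quad\text{for all }f\in E.
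\]
\end{theorem}

\begin{proof}
Let $e_1,\dots,e_n$ be a basis of $E$ and $e=(e_1,\dots,e_n)$. Push the measure
$\|e(\omega)\|_2^p\,d\mu(\omega)$ forward by $e/\|e\|_2$. This gives a finite
measure $\sigma$ on $S^{n-1}$ with
\[
\Big\|\sum_kx_ke_k\Big\|_p^p=\int_{S^{n-1}}|\langle x,v\rangle|^p\,d\sigma(v).
\]
This function of $x$ is continuous and positive on $S^{n-1}$. By uniform
continuity of the integrand, we can replace $\sigma$ by a finitely supported
measure with relative error at most $\eta/3$. Now apply Theorem \ref{A} with
$\eta/3$.
\end{proof}

\begin{remark}
The order $n/\eta^2$ in Theorem \ref{A} cannot be improved for any $p$, in the
range $n^{-1/2}\le\eta\le c$. Take for $V$ the vectors $(x_a-x_b)_{ab}$ indexed
by the edges of a graph on $n$ vertices. Testing \eqref{sparse} on
$x\in\{0,1\}^n$ shows that the weights approximate all cuts. For some graphs
this requires a number of edges of order $n/\eta^2$ (see \cite{CKST}).
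\end{remark}

\subsection{Applications to absolutely summing operators}

For an operator $u:E\to F$ between normed spaces and $1\le p\le q<\infty$, let
$\pi_{q,p}^{(k)}(u)$ be the least constant $A$ such that
\[
\Big(\sum_{i=1}^k\|ux_i\|^q\Big)^{1/q}
\le A\sup_{\varphi\in B_{E^*}}\Big(\sum_{i=1}^k|\varphi(x_i)|^p\Big)^{1/p}
\quad\text{for all }x_1,\dots,x_k\in E.
\]
The $(q,p)$-summing norm is $\pi_{q,p}(u)=\sup_k\pi_{q,p}^{(k)}(u)$. The case
$q=p$ of the next result answers the first half of Problem \ref{P2}.

\begin{theorem}\label{summing}
Let $\dim E=n$, $1\le p\le2$, $p\le q<\infty$ and $0<\eta<1$. There is
$k\le Cn/\eta^2$ such that every $u:E\to F$ satisfies
\[
\pi_{q,p}(u)\le\Big(\frac{1+\eta}{1-\eta}\Big)^{1/p}\pi_{q,p}^{(k)}(u).
\]
Moreover, $\pi_{q,p}(u)\le C\,\pi_{q,p}^{(n)}(u)$.
\end{theorem}

\begin{proof}
Let $x_1,\dots,x_N\in E$ and $b_i=\|ux_i\|$. Apply Theorem \ref{A} to the span
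of $(b_i^{q/p})_i$ and the vectors $(\varphi(x_i))_i$, $\varphi\in E^*$. This
space has dimension at most $n+1$. Put $z_i=\lambda_i^{1/p}x_i$. At most
$Cn/\eta^2$ of the $z_i$ are non-zero, and
$\sum_i|\varphi(z_i)|^p\le(1+\eta)\sum_i|\varphi(x_i)|^p$ for all $\varphi$.

As in the Inclusion Principle of \cite{PSS}, we use powers of the $b_i$
themselves as weights in H\"older's inequality:
\[
(1-\eta)\sum_ib_i^q\le\sum_i\|uz_i\|^pb_i^{q-p}
\le\Big(\sum_i\|uz_i\|^q\Big)^{p/q}\Big(\sum_ib_i^q\Big)^{1-p/q}.
\]
This proves the first assertion. For the second, take $\eta=1/2$ and split the
$k$ vectors into groups of at most $n$, which gives
$\pi_{q,p}^{(k)}(u)\le\lceil k/n\rceil^{1/q}\pi_{q,p}^{(n)}(u)$.
\end{proof}

\section{A domination theorem for Rademacher sums}

For $t\in\R^N$ and $r\ge1$ put
\[
K_r(t)=\inf\big\{\|t'\|_1+\sqrt r\,\|t''\|_2:\ t=t'+t''\big\}.
\]
This is a norm. It is monotone in the $|t_i|$, and $K_r\le K_{2r}\le\sqrt2K_r$.
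By Khintchine's inequality,
\begin{equation}\label{kh}
\Big(\E\Big|\sum_i\e_it_i\Big|^r\Big)^{1/r}\le K_r(t)\quad(r\ge2),
\qquad\|t\|_2\le2\,\E\Big|\sum_i\e_it_i\Big|.
\end{equation}

Oleszkiewicz asked whether domination of all one-dimensional marginals by those
of a Rademacher sum implies domination of the norms. Lata\l a \cite{Lat} reduced
this to covering the dual ball by the convex hull of a suitable sequence of
functionals; see also \cite{BM}. We need a comparison of this kind, and we
derive it from the following combination of the Bernoulli theorem of Bednorz
and Lata\l a with Talagrand's majorizing measure theorem.

\begin{theorem}[\cite{BL,Tal87}]\label{BLT}
Let $T\subset\R^N$ be finite, with $\E\max_{t\in T}\sum_i\e_it_i\le1$. There are
finite sets $T_1,T_2\subset\R^N$ with $T\subset T_1+T_2$ and $\|\xi\|_1\le C$ on
$T_1$. There are also increasing partitions $\mathcal A_k$, $k\ge0$, of $T_2$,
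with $|\mathcal A_0|=1$ and $|\mathcal A_k|\le2^{2^k}$, such that
\[
\sum_{k\ge0}2^{k/2}\operatorname{diam}A_k(\zeta)\le C\quad\text{for all }\zeta\in T_2.
\]
Here $A_k(\zeta)$ is the cell of $\mathcal A_k$ containing $\zeta$, and the
diameter is Euclidean.
\end{theorem}

The obstacle is that $T_1$ and $T_2$ need not lie in the span of $T$, which is
where our hypothesis will hold. We stay inside that span by chaining along
conditional expectations.

\subsection{The domination theorem}

The next lemma deals with the $\ell_1$ part.

\begin{lemma}\label{filt}
Let $\xi$ be a random vector in $\R^N$, defined on a finite probability space,
with $\|\xi\|_1\le1$. Let $\mathcal A_k$ be increasing partitions of that space,
with $|\mathcal A_0|=1$ and $|\mathcal A_k|\le2^{2^k}$. There are increasing
partitions $\mathcal F_k$ refining $\mathcal A_k$, with $|\mathcal F_0|=1$ and
$\log|\mathcal F_k|\le C_12^k$, such that $\xi_k=\E[\xi\,|\,\mathcal F_k]$
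satisfies
\[
\sum_{k\ge0}\E K_{2^k}(\xi_{k+1}-\xi_k)\le C
\qquad\text{and}\qquad\E\|\xi-\xi_k\|_1\to0 .
\]
\end{lemma}

\begin{proof}
Together with $\mathcal F_k$ we construct an $\mathcal F_k$-measurable set
$S_k\subset[N]$ with $|S_k|<2^k$, and an $\mathcal F_k$-measurable vector $a_k$
supported in $S_k$. We shall have $\rho_k:=\|\xi\one_{S_k}-a_k\|_1\le1$. Start
with $S_0=\emptyset$ and $a_0=0$.

Given stage $k$, let $m_k=\E[\,|\xi|\,|\,\mathcal F_k]\,\one_{[N]\setminus S_k}$,
where $|\xi|$ is taken coordinatewise. Let $D_k$ consist of the $2^k$ indices
outside $S_k$ at which $m_k$ is largest, or of all the remaining indices if
there are fewer. Ties are broken by the order of $[N]$. Put
$S_{k+1}=S_k\cup D_k$ and $v=\xi\one_{S_{k+1}}-a_k$, so that
\[
\|v\|_1=\rho_k+\|\xi\one_{D_k}\|_1\le2 .
\]
For $0\le j\le k+1$, the $\ell_1$ ball of radius $2^{1-j}$ in $\R^{S_{k+1}}$ has
a $2^{-j-1}$-net with at most $9^{|S_{k+1}|}$ points. Fix such nets on each atom
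of $\mathcal F_k$. Among their points and $0$, choose $v'$ with
\[
\|v-v'\|_1\le\max\big\{\tfrac12\|v\|_1,\,2^{-k-1}\big\}.
\]
Put $a_{k+1}=a_k+v'$, and let $\mathcal F_{k+1}$ be generated by $\mathcal F_k$,
$v'$ and $\mathcal A_{k+1}$. Each atom splits into at most $\exp(C2^k)$ pieces,
which gives the bound on $|\mathcal F_k|$. Also $\rho_{k+1}\le1$ and
\[
\rho_{k+1}\le\tfrac12\big(\rho_k+\|\xi\one_{D_k}\|_1\big)+2^{-k-1}.
\]
The sets $D_k$ are disjoint. Hence $\sum_k\rho_k\le3$, and the numbers
$\beta_k=\E\|\xi\one_{D_k}\|_1$ satisfy $\sum_k\beta_k\le1$. For large $k$ we
have $S_k=[N]$, and so $\E\|\xi-\xi_k\|_1\le2\E\rho_k\to0$.

We split the increment $\xi_{k+1}-\xi_k$ into three parts. On $S_k$ it is a
difference of two conditional expectations of $\xi\one_{S_k}-a_k$, so its
expected $\ell_1$ norm is at most $2\E\rho_k$. On $D_k$ its expected $\ell_1$
norm is at most $2\beta_k$. Outside $S_{k+1}$ it is bounded coordinatewise by
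$m_k+m_{k+1}$. It therefore remains to prove that
\begin{equation}\label{mk}
\sum_k\E K_{2^k}(m_k)\le C.
\end{equation}

Let $\tau_{k,j}$ be the sum of the $2^{k+j}$ largest entries of $m_k$. The
entries with rank in $(2^{k+j},2^{k+j+1}]$ form a vector of Euclidean norm at
most $2^{-(k+j)/2}\tau_{k,j}$. Thus
\[
K_{2^k}(m_k)\le\tau_{k,0}+\sum_{j\ge0}2^{-j/2}\tau_{k,j}.
\]
Now $\E\tau_{k,j}=\E\|\xi\one_B\|_1$ for an $\mathcal F_k$-measurable set
$B\subset[N]\setminus S_k$ with $|B|\le2^{k+j}$. The part of $B$ inside
$S_{k+j}$ lies in $D_k\cup\dots\cup D_{k+j-1}$. The rest of $B$ is
$\mathcal F_{k+j}$-measurable, so by the choice of $D_{k+j}$ it contributes at
most $\beta_{k+j}$. Therefore $\E\tau_{k,j}\le\beta_k+\dots+\beta_{k+j}$ and
$\sum_k\E\tau_{k,j}\le j+1$. This proves \eqref{mk}.
\end{proof}

\begin{theorem}\label{dom}
Let $x_1,\dots,x_N$ belong to a finite-dimensional normed space $E$, and write
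$\widehat\varphi=(\varphi(x_i))_{i\le N}$ for $\varphi\in E^*$. Let $Y$ be a
random vector in $E$ such that
\begin{equation}\label{weak}
\big(\E|\varphi(Y)|^r\big)^{1/r}\le K_r(\widehat\varphi)
\quad\text{for all }\varphi\in E^*\text{ and }r\ge2 .
\end{equation}
Then $\E\|Y\|\le C\,\E\|\sum_i\e_ix_i\|$.
\end{theorem}

By \eqref{kh}, the hypothesis holds whenever the moments of each $\varphi(Y)$
are bounded by those of $\varphi(\sum_i\e_ix_i)$.

\begin{proof}
By \eqref{weak}, $Y$ is integrable and lies almost surely in the span of the
$x_i$. So we may assume that the $x_i$ span $E$ and that
$\E\|\sum_i\e_ix_i\|=1$. Then $\varphi\mapsto\widehat\varphi$ is injective, and
$\|\widehat\varphi\|_2\le2$ on $B_{E^*}$ by \eqref{kh}.

Take a finite set $\Phi\subset B_{E^*}$ with
$\|x\|\le2\max_{\phi\in\Phi}\phi(x)$ for all $x\in E$. Let $\varphi$ be a random
element of $\Phi$, depending on $Y$, with $\|Y\|\le2\varphi(Y)$. Theorem
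\ref{BLT}, applied to $T=\{\widehat\phi:\phi\in\Phi\}$, gives
$\widehat\varphi=\xi+\zeta$, where $\xi\in T_1$ and $\zeta\in T_2$ are functions
of $\varphi$. Apply Lemma \ref{filt}, on $\Phi$ with the law of $\varphi$, to
$\xi/C$ and to the partitions induced by $A_k(\zeta)$. Put
\[
\varphi_k=\E[\varphi\,|\,\mathcal F_k]\in B_{E^*},\qquad
\Delta_k=\varphi_{k+1}-\varphi_k,\qquad\omega_k=K_{2^k}(\widehat{\Delta_k}).
\]
We have $\widehat{\varphi_k}=\xi_k+\zeta_k$, where
$\zeta_k=\E[\zeta\,|\,\mathcal F_k]$. The vectors $\zeta$, $\zeta_k$ and
$\zeta_{k+1}$ all lie in the convex hull of $A_k(\zeta)$. Theorem \ref{BLT} and
Lemma \ref{filt} therefore give
\[
\sum_k\E\omega_k\le C,\qquad\omega_k\le4\cdot2^{k/2},\qquad
\varphi_k\to\varphi\ \text{ almost surely}.
\]

Fix $k$ and put $r=2^{k+1}$. The random functional $\Delta_k$ takes at most
$e^{C_1r}$ values. Let $Z$ be the maximum of $|\delta(Y)|/K_r(\widehat\delta)$
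over its non-zero values $\delta$, with $Z=0$ if there are none. By
\eqref{weak}, $\E Z^r\le e^{C_1r}$. With $B=2e^{C_1}$ we get
\[
\E\big[Z\one_{\{Z>B\}}\big]\le B^{1-r}\,\E Z^r\le B\,2^{-r}.
\]
Since $|\Delta_k(Y)|\le\sqrt2\,Z\omega_k$, it follows that
\[
\E|\Delta_k(Y)|\le\sqrt2\,B\Big(\E\omega_k+4\cdot2^{k/2}\,2^{-2^{k+1}}\Big).
\]
The sum over $k$ is bounded by an absolute constant. Finally, $\varphi_0$ is
deterministic, so $\E|\varphi_0(Y)|\le K_2(\widehat{\varphi_0})\le2\sqrt2$. By
dominated convergence,
\[
\E\|Y\|\le2\lim_k\E\varphi_k(Y)
\le2\,\E|\varphi_0(Y)|+2\sum_k\E|\Delta_k(Y)|\le C.\qedhere
\]
\end{proof}

\subsection{Application: Rademacher cotype with $n$ vectors}

For $2\le q<\infty$ and $u:E\to F$, let $C_q^{(k)}(u)$ be the least constant $A$
such that
\[
\Big(\sum_{i=1}^k\|ux_i\|^q\Big)^{1/q}\le A\,\E\Big\|\sum_{i=1}^k\e_ix_i\Big\|
\quad\text{for all }x_1,\dots,x_k\in E,
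\]
and let $C_q(u)=\sup_kC_q^{(k)}(u)$. For the identity of $E$ this is the
Rademacher cotype $q$ constant of $E$. The argument of \cite{TJ79} uses the
rotation invariance of Gaussian sums and does not apply here. For $q>2$, Junge
\cite{Junge} showed that $n$ times a power of $\log n$ vectors suffice for the
cotype constant of an $n$-dimensional space.

We first need a one-sided selection that controls all the norms $K_r$ at once.

\begin{lemma}\label{one}
There is an absolute integer $C_0$ with the following property. Let
$V\subset\R^N$ have dimension at most $n$, let $m=C_0n$, and let $0<\pi_i\le1$
satisfy $\sum_i\pi_i=m$. Then there are indices $i_1,\dots,i_m\in[N]$, not
necessarily distinct, and $I\subset[m]$ with $|I|\ge m/2$, such that
\[
K_r\big((t_{i_l}/\sqrt{\pi_{i_l}})_{l\in I}\big)\le5000\,K_r(t)
\quad\text{for all }t\in V\text{ and }r\ge1 .
\]
\end{lemma}

\begin{proof}
Let $\psi(x)=\min\{1,x^2\}$ and write $\widetilde t_l=t_{i_l}/\sqrt{\pi_{i_l}}$.
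Apply \eqref{vc2} with $\mu(\{i\})=\pi_i/m$ to the space of vectors
$(t_i/\sqrt{\pi_i})_i$, $t\in V$. If $C_0$ is large enough, we can fix
$i_1,\dots,i_m$ so that
\begin{equation}\label{count}
\#\{l:|\widetilde t_l|>1\}\le\sum_{i:\,t_i^2>\pi_i}\pi_i+\frac m{16}
\le\sum_i\psi(t_i)+\frac m{16}\quad\text{for all }t\in V.
\end{equation}

Let $\mathcal G\subset\R^m$ be the convex set of all vectors
$g_l=\sum_j\alpha_j\psi(\widetilde t^{\,j}_l)$, where the sum is finite,
$\alpha_j\ge0$, $t^j\in V$ and $\sum_j\alpha_j\sum_i\psi(t_i^j)\le m/16$. We
claim that each $g\in\mathcal G$ has at most $m/4$ coordinates larger than $50$.

To see this, take Poisson variables $P_j$ with means $\alpha_j$ and standard
Gaussian variables $\gamma_j$, all independent. Put
$\zeta=\sum_j\sqrt{P_j}\,\gamma_jt^j\in V$. As the $P_j$ are integers,
\[
\E\psi(\zeta_i)\le\E\min\Big\{1,\sum_jP_j(t_i^j)^2\Big\}
\le\sum_j\alpha_j\psi(t_i^j).
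\]
So \eqref{count} gives $\E\,\#\{l:|\widetilde\zeta_l|>1\}\le m/8$.

Suppose now that $g_l>50$. The variable $\sum_jP_j\psi(\widetilde t^{\,j}_l)$
has mean $g_l$ and variance at most $g_l$. By Chebyshev's inequality it is at
least $25$ with probability at least $0.9$. On that event, conditionally on the
$P_j$, the variable $\widetilde\zeta_l$ is centred Gaussian with variance at
least $25$. Hence $\PP(|\widetilde\zeta_l|>1)\ge0.9\cdot0.8>1/2$, and the claim
follows.

Let $\mathcal W=\{w\in[0,1]^m:\sum_lw_l\ge3m/4\}$. By the claim, for each
$g\in\mathcal G$ the indicator $w$ of $\{l:g_l\le50\}$ belongs to $\mathcal W$,
and it satisfies $\langle w,g\rangle\le50m$. Lemma \ref{kf} gives one
$w\in\mathcal W$ with this inequality for all $g\in\mathcal G$. The set
$I=\{l:w_l\ge1/2\}$ has at least $m/2$ elements. Testing on a single $t\ne0$
with weight $\alpha=m/(16\sum_i\psi(t_i))$ yields
\begin{equation}\label{psi}
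\sum_{l\in I}\psi(\widetilde t_l)\le1600\sum_i\psi(t_i)\quad\text{for all }t\in V.
\end{equation}

Put $H(x)=\int_1^\infty\psi(x/s)\,ds$. Then $H(x)=x^2$ for $|x|\le1$ and
$H(x)=2|x|-1$ for $|x|\ge1$, so $H(a+b)\le2|a|+b^2$. By integration,
\eqref{psi} also holds with $H$ in place of $\psi$.

If $K_r(t)<r$, then $t=t'+t''$ with $\|t'\|_1\le r$ and $\|t''\|_2^2\le r$.
Hence $\sum_iH(t_i)\le3r$ and $\sum_{l\in I}H(\widetilde t_l)\le4800r$.
Separating the coordinates of modulus larger than $1$ from the others, we get
\[
K_r\big((\widetilde t_l)_{l\in I}\big)\le4800r+\sqrt{4800}\,r\le5000r .
\]
Homogeneity concludes the proof.
\end{proof}

The second half of Problem \ref{P2} now follows.

\begin{theorem}\label{cotype}
If $\dim E=n$ and $2\le q<\infty$, then every operator $u:E\to F$ satisfies
\[
C_q(u)\le C\,C_q^{(n)}(u).
\]
\end{theorem}

\begin{proof}
Let $m=C_0n$. Deleting vectors does not increase a Rademacher average.
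Splitting into groups of $n$ therefore gives
$C_q^{(2m)}(u)\le(2C_0)^{1/q}C_q^{(n)}(u)$, and it suffices to bound $C_q(u)$ by
a multiple of $C_q^{(2m)}(u)$.

Let $x_1,\dots,x_N\in E$ and $a_i=\|ux_i\|^q$. We may assume that all $a_i>0$
and that $\sum_ia_i=1$. Put $b=\E\|\sum_i\e_ix_i\|$. We must show that
$1\le C\,C_q^{(2m)}(u)\,b$.

Fewer than $2m$ indices have $a_i>1/(2m)$. If their $a_i$ add up to at least
$1/2$, we are done. Otherwise we delete these indices. The remaining $a_i$ have
sum $a\ge1/2$, and the numbers $\pi_i=ma_i/a$ lie in $(0,1]$ and add up to $m$.

Apply Lemma \ref{one} to $V=\{(\varphi(x_i))_i:\varphi\in E^*\}$, and put
$z_l=x_{i_l}/\sqrt{\pi_{i_l}}$ for $l\in I$. By \eqref{kh}, the random vector
$Y=\frac1{5000}\sum_{l\in I}\e_lz_l$ satisfies \eqref{weak}. Theorem \ref{dom}
gives
\[
\E\Big\|\sum_{l\in I}\e_lz_l\Big\|\le Cb .
\]
On the other hand, since $q\ge2$ and $\pi_i\le1$,
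\[
\sum_{l\in I}\|uz_l\|^q=\sum_{l\in I}\pi_{i_l}^{-q/2}a_{i_l}
\ge|I|\,\frac am\ge\frac14 .
\]
As $|I|\le m$, we conclude that $1/2\le4^{-1/q}\le C\,C_q^{(m)}(u)\,b$.
\end{proof}

\section{Other exponents}

The constant in Theorem \ref{A} does not depend on $p$, so we may let $p$ tend
to $0$.

\begin{theorem}
Theorem \ref{A} remains true for $p=0$, with $|f_i|^0$ read as
$\one_{\{f_i\ne0\}}$.
\end{theorem}

\begin{proof}
Discard the coordinates that vanish on all of $V$, and choose $f\in V$ with no
zero coordinate. Testing \eqref{sparse} on this $f$ shows that the weights stay
bounded as $p\to0$. Any limit point of the weights has at most $Cn/\eta^2$
non-zero coordinates, and \eqref{sparse} passes to the limit for each element
of $V$.
\end{proof}

\begin{remark}
Let $p>2$ and $k=\lceil p/2\rceil$. Since $|f|^p=|f^k|^{p/k}$, Theorem \ref{A}
applies to the span of the $k$-th powers of the elements of $V$. This gives
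\eqref{sparse} with $C\binom{n+k-1}{k}\eta^{-2}$ weights. For even $p$ it
recovers the sharp order $n^{p/2}$ due to Schechtman \cite{Sch11}. For the other
values of $p>2$ it is weaker than the bound $n^{p/2}\log n$ of \cite{BLM}, and
we do not settle whether that logarithm can be removed. The obstacle is Lemma
\ref{stable}, since there are no $p$-stable variables for $p>2$.
\end{remark}

\begin{thebibliography}{99}
\bibitem{BSS} J. Batson, D. Spielman and N. Srivastava, Twice-Ramanujan
sparsifiers, SIAM J. Comput. 41 (2012).
\bibitem{BL} W. Bednorz and R. Lata\l a, On the boundedness of Bernoulli
processes, Ann. of Math. 180 (2014).
\bibitem{BM} W. Bednorz and R. Martynek, On a contraction property of Bernoulli
canonical processes, Bull. Pol. Acad. Sci. Math. 67 (2019).
\bibitem{BLM} J. Bourgain, J. Lindenstrauss and V. Milman, Approximation of
zonoids by zonotopes, Acta Math. 162 (1989).
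\bibitem{BT} J. Bourgain and L. Tzafriri, Invertibility of ``large''
submatrices with applications to the geometry of Banach spaces and harmonic
analysis, Israel J. Math. 57 (1987).
\bibitem{CKST} C. Carlson, A. Kolla, N. Srivastava and L. Trevisan, Optimal
lower bounds for sketching graph cuts, Proc. SODA 2019.
\bibitem{ES} R. Eldan and M. Singh, Efficient algorithms for discrepancy
minimization in convex sets, Random Structures Algorithms 53 (2018).
\bibitem{JS94} W. B. Johnson and G. Schechtman, Computing $p$-summing norms
with few vectors, Israel J. Math. 87 (1994).
\bibitem{JS01} W. B. Johnson and G. Schechtman, Finite dimensional subspaces of
$L_p$, in: Handbook of the Geometry of Banach Spaces, Vol. I, 2001.
\bibitem{Junge} M. Junge, How many vectors are needed to compute
$(p,q)$-summing norms?, preprint, 1993.
\bibitem{Lat} R. Lata\l a, On weak tail domination of random vectors, Bull.
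Pol. Acad. Sci. Math. 57 (2009).
\bibitem{Mau} B. Maurey, Th\'eor\`emes de factorisation pour les op\'erateurs
lin\'eaires \`a valeurs dans les espaces $L^p$, Ast\'erisque 11 (1974).
\bibitem{McD} C. McDiarmid, On the method of bounded differences, in: Surveys
in Combinatorics, 1989.
\bibitem{PSS} D. Pellegrino, J. Santos and J. B. Seoane-Sep\'ulveda, Some
techniques on nonlinear analysis and applications, Adv. Math. 229 (2012).
\bibitem{RR20} V. Reis and T. Rothvoss, Linear size sparsifier and the geometry
of the operator norm ball, Proc. SODA 2020.
\bibitem{RR26} V. Reis and T. Rothvoss, Linear-size $\ell_1$ sparsifiers,
preprint, 2026.
\bibitem{Roth} T. Rothvoss, Constructive discrepancy minimization for convex
sets, SIAM J. Comput. 46 (2017).
\bibitem{Sch87} G. Schechtman, More on embedding subspaces of $L_p$ in
$\ell_r^n$, Compositio Math. 61 (1987).
\bibitem{Sch11} G. Schechtman, Tight embedding of subspaces of $L_p$ in
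$\ell_p^n$ for even $p$, Proc. Amer. Math. Soc. 139 (2011).
\bibitem{SZ} G. Schechtman and A. Zvavitch, Embedding subspaces of $L_p$ into
$\ell_p^N$, $0<p<1$, Math. Nachr. 227 (2001).
\bibitem{Sza} S. J. Szarek, Computing summing norms and type constants on few
vectors, Studia Math. 98 (1991).
\bibitem{Tal87} M. Talagrand, Regularity of Gaussian processes, Acta Math. 159
(1987).
\bibitem{Tal90} M. Talagrand, Embedding subspaces of $L_1$ into $\ell_1^N$,
Proc. Amer. Math. Soc. 108 (1990).
\bibitem{Tal95} M. Talagrand, Embedding subspaces of $L_p$ in $\ell_p^N$, in:
Geometric Aspects of Functional Analysis, Oper. Theory Adv. Appl. 77, 1995.
\bibitem{TJ79} N. Tomczak-Jaegermann, Computing 2-summing norm with few
vectors, Ark. Mat. 17 (1979).
\bibitem{TJ89} N. Tomczak-Jaegermann, Banach--Mazur Distances and
Finite-Dimensional Operator Ideals, Longman, 1989.
\bibitem{Ver} R. Vershynin, High-Dimensional Probability, Cambridge University
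Press, 2018.
\bibitem{Zva} A. Zvavitch, More on embedding subspaces of $L_p$ into
$\ell_p^N$, $0<p<1$, in: Geometric Aspects of Functional Analysis, Lecture
Notes in Math. 1745, 2000.
\end{thebibliography}
\end{document}
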